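# Hard Ball Systems Are Polynomially Mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the motion of $N\ge2$ elastic balls, of common radius and arbitrary masses, on a flat torus of dimension at least two. This flow is known to be completely hyperbolic and ergodic. We prove that its correlations decay polynomially for all Hölder observables. The only hypothesis is that the configuration space has no cusps, which holds for all small radii and fails for at most finitely many. In particular, time averages converge to phase averages at a polynomial rate. This is a quantitative form of the Boltzmann–Sinai ergodic hypothesis.

## 1. Introduction

The hard ball gas is the standard test of the idea that collisions drive a mechanical system to equilibrium. One may ask whether this happens, and how fast.

The first question has been settled. Sinai [Sin(1970)] proved ergodicity for two discs, Sinai and Chernov [S-Ch(1987)] for two balls, and Krámli, Simányi and Szász [K-S-Sz(1991)] for three. Complete hyperbolicity for any number of balls was obtained in [S-Sz(1999)] for typical masses and radii. Simányi [Sim(2002)] removed the exceptional parameters by working with cylindric billiards, and completed the proof of ergodicity in [Sim(2009)] and [Sim(2013)].

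Rates of mixing are known for strictly dispersing billiards, which among hard ball systems means $N=2$. In the plane, exponential mixing was proved for the collision map in [Y(1998)] and [Ch(1999)], and for the finite horizon flow in [B-D-L(2018)]. For the infinite horizon flow the bound is $O(1/t)$ [B-B-M(2019)]. In higher dimensions there are the conditional result [B-T(2008)] and the recent theorem [C-C-L(2026)] on the collision map for spherical scatterers with finite horizon in dimension three.

For $N\ge3$ we know of no rate in the literature, even for time averages. Here the hyperbolicity is not uniform, multiple collisions make the flow discontinuous, and the known passage from local to global ergodicity is not quantitative.

**1.1. The system.** Consider $N\ge2$ balls of radius $r<1/4$ and masses $m_i>0$ in $\mathbb R^\nu/\mathbb Z^\nu$, $\nu\ge2$. We fix the total momentum at zero, factor out translations, and use the kinetic energy metric. This gives a billiard in a flat torus of dimension $d=\nu(N-1)$, with one cylindric scatterer $C_a$ for each pair $a$ of balls [Sim(2002), §2.4].

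Let $\mathbf Q$ be the closure of a connected component of the free region. Let $\mathbf M=\mathbf Q\times\mathbb S^{d-1}$, with flow $S^t$ and Liouville probability measure $\mu$. Write $n_a$ for the outer unit normal of $C_a$. We say that $\mathbf Q$ has *no cusps* if
$$
\text{for each }q\in\partial\mathbf Q\text{ there is }e\text{ with }\langle e,n_a(q)\rangle>0\text{ whenever }q\in\partial C_a. \tag{1.1}
$$
This holds if $2rN<1$, since every cluster of touching balls then lifts to $\mathbb R^\nu$ and can be dilated. It can fail only if $2r$ is a critical value of the minimal distance between centers. That function is semialgebraic, so it has finitely many critical values.

**Theorem.** *Assume that $\mathbf Q$ has no cusps. There is $\alpha\in(0,1)$ such that, for every $\beta\in(0,1]$, all $\beta$-Hölder functions $\varphi,\psi$ on $\mathbf M$, and all $t\ge1$,*
$$
\Big|\int(\varphi\circ S^t)\,\psi\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le C_\beta\|\varphi\|_{C^\beta}\|\psi\|_{C^\beta}\,t^{-\alpha\beta}.
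$$

**Corollary of the theorem.** *The difference $T^{-1}\int_0^T\varphi\circ S^t\,dt-\int\varphi\,d\mu$ is $O(T^{-\alpha\beta/2})$ in $L^2$. It is $O(T^{-\alpha'})$ almost everywhere, for some $\alpha'=\alpha'(\beta)>0$.*

The first assertion follows by integration. The second follows from the Borel–Cantelli lemma along $T=n^k$, with $k$ large.

**Organization of the paper.** After the preparations of Section 2, the proof has three steps.

**Step 1 (Sections 3–5).** Outside a polynomially small set, orbits become hyperbolic in polynomial time. This includes the orbits issuing from singularities, so it is a quantitative Chernov–Sinai Ansatz.

**Step 2 (Sections 6–7).** Slow mixing would produce a non-constant, almost invariant function. Such a function is Hölder continuous in the mean, even near the singularities.

**Step 3 (Sections 8–9).** An energy identity shows that the function is almost constant. This replaces the topological part of the classical proof, and the ergodicity theorem is not used.

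Several ideas are borrowed. Section 4 is a quantitative version of Key Lemma 3.17 of [Sim(2002)]. Section 5 adapts the tail bound of [S-Ch(1987)] and the growth of invariant hypersurfaces from [Ch-Sim(2007)] and [Sim(2009)]. Its first lemma resembles the splitting of generalized diagonals in [Sch(2013)]. The identity of Section 9 is a Pestov identity. For the sign of its boundary term see [I-S(2016)], which follows work of Eskin. Identities of this type were applied to rough invariant functions of triangular billiards in [O(2026)], building on work of Forni and Moll.

## 2. Prerequisites

**2.1. The cylinders.** Let $L_a$ be the $\nu$-dimensional base space of $C_a$, $P_a$ the orthogonal projection onto it, and $r_a$ the radius. Let $d_a(q)$ be the distance to $C_a$, modified far from $C_a$ so as to be smooth and positive. Near $C_a$ put $n_a=\nabla d_a$ and $\kappa_a=\langle v,n_a\rangle$, and let $h_a$ be the reflection in $n_a^\perp$. We use four facts.

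**(F1)** Under (1.1), the number of collisions on an orbit segment of length one is bounded [B-F-K(1998)].

**(F2)** The normals of two or three cylinders meeting at a point of $\mathbf Q$ are linearly independent. This is clear unless the three pairs form a triangle. In that case dependence makes the three contact vectors parallel. They have length $2r<1/2$ and their sum is a lattice vector, so they point the same way. This contradicts (1.1).

**(F3)** If a set of pairs forms a connected graph on all the balls, the groups $SO(L_a)$ generate a compact connected group which is transitive on $\mathbb S^{d-1}$ [S-Sz(2000)].

**(F4)** In the unit ball of $\mathbb R^n$, the $\lambda$-neighborhood of the zero set of a nonzero polynomial of degree $k$ has volume at most $C_nk^n\lambda$ [W(1993)]. Further, let $\phi\ge0$ be semialgebraic on a bounded semialgebraic set of dimension $k$, and vanish only on a set of lower dimension. Then $\{\phi\le\theta\}$ has $k$-dimensional measure at most $C\theta^c$, by Łojasiewicz's inequality and the tube estimates of [Y-C(2004)].

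**2.2. Conventions.** Constants $c,C>0$ depend on the system and may change from line to line.

For changes of variables we let the speed vary in a fixed compact interval, and write vol for $dq\,dv$. Notions defined at unit speed are extended by homogeneity.

A moment is *nice* if no collision occurs within time $c_0$ of it. By (F1) we can choose $c_0$ so that every unit time interval contains a free flight of duration $20c_0$. Nice moments are always selected near the middle of such a flight, so that they stay nice under perturbation.

The *flux* of a family of events on orbits is their mean number per unit time. If one family injects into another along orbits, its flux is not larger. Collisions with normal speed $\kappa\le\epsilon$ have flux $O(\epsilon^2)$. Hence $\kappa^{-3/2}\in L^{5/4}$ for the flux measure on collisions.

**2.3. Jacobi fields.** Unfold a segment of duration $T$, with collision times $t_j$, by its own reflections. A linearized displacement $J(t)$ is then continuous and piecewise affine, and $J'$ jumps by $E_j^*E_jJ(t_j)$. Here
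$$
E=\sqrt{2\kappa/r_a}\,D,\qquad D\alpha=P_a\alpha+\kappa^{-1}\langle\alpha,n_a\rangle P_av,
$$
where $v$ is the incoming velocity and $\kappa=|\kappa_a|$. The function $|J|$ is convex. The *energy* of $J$ is
$$
\mathcal E(J)=\int_0^T|J'|^2dt+\sum_j|E_jJ(t_j)|^2=\langle J,J'\rangle\Big|_0^T .
$$
If $J(T)=0$, then $J'(0)=-BJ(0)$ with $B=B^*\ge1/T$. In terms of the endpoints of the segment,
$$
\mathrm{vol}=|\det\mathcal J|^{-1}dq_0\,dq_T,\qquad \mathcal J=\partial q_T/\partial v_0. \tag{2.1}
$$

**2.4. Visits and rays.** An *$\ell$-visit* is a passage of an orbit through the set
$$
\bigcup_{a\ne b}\{d_a+d_b\le\ell\}\ \cup\ \bigcup_a\{d_a\le\ell,\ \kappa_a^2\le\ell|P_av|^2+\ell^{6/5}\}.
$$
A *singular point* $\omega=(q,v)$ is of one of two kinds.

- At a *tangency*, $d_a=\kappa_a=0$. We put $\mathsf n=n_a$.
- At a *corner*, $d_a=d_b=0$ and $\kappa_a,\kappa_b>0$. We let $\mathsf n$ be a unit vector in $\operatorname{span}(n_a,n_b)\cap v^\perp$.

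The point is *$L$-simple* if all other cylinders are at distance at least $1/L$ and its velocity satisfies the following. At a tangency, $|P_av|\ge1/L$. At a corner, $v$ has normal component at least $1/L$ to each of the boundedly many walls obtained by unfolding the tangent wedge through an angle $2\pi$ on either side.

The *ray* $(\omega,p)$ is the orbit that leaves along the line $q+p\mathsf n+tv$. We ignore any overlap of the beginning of this line with the cylinders at $q$. Let $\mathcal R_s(L)$ consist of the rays with $\omega$ $L$-simple and $|p|\le cs$.

Fix a small $\gamma\le1/200$ and put $\mathcal R_s=\mathcal R_s(s^{-\gamma})$. The *mass* $\pi_s$ on $\mathcal R_s$ is the flux divided by $s$. An $\ell$-visit is *$L$-simple* if its outgoing orbit and its reversed incoming orbit lie in $\mathcal R_{C\ell}(L)$.

**Lemma 2.2.** *Let $L\le\ell^{-\gamma}$.*

*(a) The $\ell$-visits have flux $O(\ell)$, and those that are not $L$-simple have flux $O(\ell/L)$. Also $\pi_\ell(\mathcal R_\ell)\asymp1$ and $\pi_\ell(\mathcal R_\ell\setminus\mathcal R_\ell(L))=O(1/L)$.*

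*(b) Every ray of $\mathcal R_\ell(L)$ issues from an $\ell$-visit. It then has no collision and no other visit for time $c/L$.*

**Proof.** Lines passing a cylinder have flux $|P_av|\,dp\,d\mathsf n\,dq'dv$, up to bounded factors, where $q'\in L_a^\perp$. A tangential visit has $|p|\le C(\ell+\ell^{6/5}|P_av|^{-2})$. Integration gives (a) for these visits.

A corner visit spends time at least $c\ell$ in $\{d_a+d_b\le2\ell\}$, a set of volume $O(\ell^2)$. By (F2), simplicity fails on a fraction $O(1/L)$ of this set. Elsewhere the motion is that in a flat wedge, up to errors $L^C\ell^2$ in position and $L^C\ell$ in velocity. In a flat wedge, reflections preserve the distance of the line from the vertex. This proves (a). Part (b) follows from the same two descriptions. ∎

## 3. Perturbing Long Segments

Fix a nonsingular segment of duration $T$, with normal speeds $\kappa_j$. Declare one or both of its ends *moving*. For a moving end let $\tau$ be the time to the nearest collision on either side, truncated at $\min(1,T)$. Put
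$$
W=1+T+\sum_j\kappa_j^{-3/2}+\sum_{\text{moving ends}}\tau^{-2}{\sum_j}'\kappa_j^{-3/2},
\qquad
W'=1+\sum_j\big(\kappa_j^{-2}+(\kappa_jT)^{-1}\big).
$$
The primed sum is over the collisions within time one of that end.

A *phantom segment* is a sequence of lines obeying the reflection law at the same cylinders, in the same order. Its collision times need not be ordered, and it may cross other cylinders. We describe it by its unfolded displacement $J$ from the given segment, which is affine on each $(t_j,t_{j+1})$.

**Key Lemma 3.1.** *Let $w=W$ or $w=W'$. For complex displacements $\zeta$ of the moving ends with $|\zeta|\le c/w$, there is a phantom segment, analytic in $\zeta$, with the following properties.*

*(a) $|J|\le C|\zeta|$ and $|J'|\le C|\zeta|/\min(1,T,\min_j\kappa_j)$. Each $\kappa_j$ changes by at most a factor two, and $t_j$ by $O(|\zeta|/\kappa_j)$. If $|\zeta|\le\rho\le c/W$ and $\tau\ge\rho^{1/100}$, then $|J'|\le C\rho^{0.65}$.*

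*(b) $\det\mathcal J(\zeta)/\det\mathcal J(0)=1+O(w|\zeta|)$.*

*(c) If only the initial end moves and $\zeta=ze$, with $e$ a real unit vector, then*
$$\langle e,J'(0)\rangle=-z\langle Be,e\rangle\,(1+O(w|z|)).$$

**Proof.** *Norms.* By (F1), cut $[0,T]$ into at least two blocks of length comparable to $\min(1,T)$ and at most one. Make the cuts at midpoints of free intervals of comparable length. Let $\lambda_j$ be the minimum of $1$, $T$, and the $\kappa_i$ in the block of $t_j$. Fix $\theta_*\ge0$, and let $\theta_j$ be the maximum of $\theta_*$, $\lambda_j$, and the distance from $t_j$ to the moving ends. Put
$$
\|J\|=\sup|J|+\max_j\sqrt{\theta_j}\big(|E_jJ(t_j-)|+\sqrt{\lambda_j}\,|J'(t_j\pm)|\big).
$$
A *source* at $t_j$ is an extra jump $\chi$ of $J$ together with an extra jump $E_j^*\phi+\psi$ of $J'$. Its norm is
$$
\sqrt{\theta_j/\lambda_j}\,|\chi|+\sqrt{\theta_j}\,|\phi|+\theta_j|\psi|.
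$$

*Linear estimates.* Let $J$ be a Jacobi field with end values at most $\rho$, vanishing at a fixed end, and with $\theta_*\mathcal E(J)\le\rho^2$. We claim that $\|J\|\le C\rho$.

Convexity gives $|J|\le\rho$. Since $(|J|^2)''$ is twice the energy density, the energy at distance at least $\theta$ from the moving ends is $O(\rho^2/\theta)$. With $\|E_j\|\le C\lambda_j^{-1/2}$ this gives $|E_jJ|\le C\rho\theta_j^{-1/2}$. The same bounds give $|J'|\le C\rho(\theta_j\lambda_j)^{-1/2}$ on the free interval at an inner end of the block. The boundedly many jumps of $J'$ between that interval and $t_j$ obey this bound too.

Next, the solution with zero end values and one source of norm one at $t_j$ has $\|J\|\le C$. Indeed, its energy equals
$$
-\langle E_jJ(t_j-),\phi\rangle-\langle J(t_j-),\psi\rangle-\langle\chi,J'(t_j+)\rangle .
$$
Treat the three components of the source separately. For $\psi$ use $|J(t_j)|\le\sqrt{\theta_j\mathcal E}$, and for $\chi$ use $|J'(t_j+)|\le C\sqrt{\mathcal E/\lambda_j}$. In each case $\mathcal E\le C/\theta_j$, and so $\sup|J|\le C$. At collisions with $\theta_i\le C\theta_j$ this energy bound suffices. At the others use the preceding argument, with distances measured from $t_j$.

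*One collision.* Drop the index $j$ and suppose $\|J\|\le\rho$. Write $\alpha=J(t_j-)$, $\beta=J'(t_j-)$, $u=P_av$, and
$$
b=\rho(\theta\lambda)^{-1/2},\qquad b_0=\min(b,\rho/\kappa),\qquad m_0=D\alpha/r_a .
$$
Then $|\beta|\le b$ and $|m_0|\le Cb_0$. Define $w_j$ by $\rho w_j=(\rho+b_0)/\lambda+(\rho+b)/\kappa$. We have both $w_j\le C\lambda^{-3/2}\min(1,\theta)^{-1/2}$ and $w_j\le C/(\kappa\lambda)$. Hence $\sum w_j\le Cw$. Assume $\rho w\le c$.

The perturbed line meets the cylinder at time $t_j+s$, with normal $n+m$, where
$$
r_am=P_a\alpha+s(u+P_a\beta),\qquad 2\langle m,n\rangle+\langle m,m\rangle=0 .
$$
(Inner products are extended bilinearly.) It meets the tangent plane at $s=\langle\alpha,n\rangle/(\kappa-\langle\beta,n\rangle)$, and the quadratic term changes $s$ by $O(b_0^2/\kappa)$. Since $|\langle\alpha,n\rangle u/\kappa|\le C(\rho+b_0)$, we get
$$
|m-m_0|\le C(\rho+b_0)b/\kappa,\qquad |m|\le Cb_0 .
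$$
The new normal speed is $\kappa'=\kappa-\langle\beta,n\rangle-\langle u+\beta,m\rangle$, and $s\kappa'=\langle\alpha,n+m\rangle-\frac{r_a}2\langle m,m\rangle$. The reflection law reads
$$
J(t_j+)-\alpha=2(s\kappa'-\langle\alpha,n\rangle)n-2s\kappa'h_am,
$$
$$
J'(t_j+)-\beta=2\langle u+\beta,m\rangle n+2\kappa'h_am=2\kappa D^*m^\perp+O(b^2),
$$
where $m^\perp$ is the component of $m$ orthogonal to $n$. Also $E^*E\alpha=2\kappa D^*m_0$. So the nonlinear part is an analytic source $N_j(J)$ with
$$
|\chi|\le C(\rho+b_0)b,\qquad|\phi|\le C\sqrt\kappa\,|m-m_0|,\qquad|\psi|\le Cb^2 .
$$
Its norm is at most $C\rho(\rho+b_0)/\lambda\le Cw_j\rho^2$. By Cauchy's estimate, its derivative has norm at most $Cw_j\rho$.

*Conclusion.* Let $G_j$ be the response to a source at $t_j$, and take $\theta_*=0$. The equation $J=J_{\rm lin}+\sum G_jN_j(J)$ is solved by contraction in $\{\|J\|\le C|\zeta|\}$. This gives (a).

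Each source depends only on incoming data, so eliminating the sources forward in time is a unipotent triangular operation. By the Schur complement formula, the ratio in (b) is therefore $\det(I-\sum G_jDN_j)$. The summands have rank at most $2d$, and their norms add up to $O(w|\zeta|)$. This gives (b).

For (c), repeat the construction with $\theta_*=1/\langle Be,e\rangle$. Let $J^e$ be the Jacobi field with end values $e$ and $0$, so that $\|J^e\|\le C$. The Wronskian $\langle J^e,J'\rangle-\langle (J^e)',J\rangle$ vanishes at $T$. It jumps at $t_j$ by at most $C\|N_j\|/\theta_j\le Cw_j|z|^2\langle Be,e\rangle$. Its value at $0$ gives (c). ∎

**Definition 3.2.** A segment is *$\ell$-regular* if $\ell W\le1$, its moving ends have $\tau\ge\ell^{1/100}$, and it has no $\ell$-visit. It may begin on the line of an $L$-simple ray, or end on the incoming line of an $L$-simple visit, at a parameter $t=O(\sqrt\ell)$. That visit is then not counted, and $\tau=c/L$.

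**Lemma 3.3.** *For an $\ell$-regular segment and $\rho\le c\ell$, the phantom segments with real $|\zeta|\le\rho$ are true segments. If $\ell'\ge\rho$, an $\ell'$-visit of one of them is accompanied by a $C\ell'$-visit of each of the others.*

**Proof.** Along a path of true segments, simultaneous positions differ by $O(\rho)$, by convexity. This settles corner visits.

Corresponding lines differ by $O(\rho)$ in position and $O(\rho^{0.65})$ in velocity. This settles a tangential visit to $C_a$, unless it occurs between the two versions of one collision time. If that collision is with $C_a$, the collision itself is a $C\ell'$-visit. Otherwise there is a corner visit.

Now move $\zeta$ away from zero. The phantom segment can cease to be true only at a tangency or a corner. This would give the original segment a $C\rho$-visit. ∎

When both ends move, the initial points of these segments form a *box* of radius $\rho$. By (2.1) and Key Lemma 3.1(b), vol is nearly uniform on a box in the coordinates $\zeta=(\zeta_0,\zeta_1)$.

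If two boxes of equal radius meet, the one of longer duration lies in a bounded enlargement of the other, by convexity and continuation. Round the durations to multiples of $\sqrt\ell$, and select disjoint boxes in order of increasing duration. This gives a Vitali principle.

**(V)** *If $E$ is covered by boxes of equal radius and fills at most a fraction $\vartheta$ of each enlarged box, then $\mathrm{vol}(E)$ is at most $C\vartheta$ times the volume of their union.*

**Lemma 3.4.** *Let $s\le\ell$ and $E\subset\mathcal R_s(\ell^{-\gamma/2})$. Suppose that an $\ell$-regular initial segment is chosen on each ray of $E$. Let $E^*$ consist of the rays in their boxes of radius $c\ell$ (take $E^*=E$ if $s\ge c\ell$). Then $\pi_s(E)\le C\pi_\ell(E^*)$.*

*If every chosen segment ends at an $\ell^{-\gamma/2}$-simple $s$-visit, then $\pi_s(E)\le C(s/\ell)\pi_\ell(E^*)$.*

**Proof.** Represent a ray by the points of its line with $|t|\le\sqrt\ell$, so that volume is comparable to $\sqrt\ell$ times flux. On a box, $p$ is $C^1$-close to $\langle\mathsf n,\zeta_0\rangle+\text{const}$. Thus $E$ fills a fraction $O(s/\ell)$, and (V) applies.

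In the second case, let $x'\in E$ lie in the enlarged box of $x$. By Lemma 3.3 it has an $\ell$-visit at the end of the segment of $x$, and none earlier. This must be its own terminal visit. So the offset there, which is $C^1$-close to $\langle\mathsf n',\zeta_1\rangle+\text{const}$, is also $O(s)$. The fraction is now $O((s/\ell)^2)$. ∎

## 4. Geometric-Algebraic Considerations

A collision sequence is *rich* if it splits into $d-1$ consecutive parts, each with a connected collision graph.

For a segment with nice ends, regard $\mathcal E$ as a quadratic form in $(J(0),J(T))\in\mathbb R^{2d}$. It is bounded, and it vanishes on the flow direction. Let $\Phi$ be the product of its $2d-1$ largest eigenvalues. This is a polynomial in the entries of $\mathcal E$, so it is bounded and analytic in $\zeta$. For $J\perp v$ we have
$$
\Phi\cdot\max|J|^2\le C\mathcal E(J). \tag{4.1}
$$

**Key Lemma 4.2.** *For $T\ge1$, the points whose segment $[0,T]$ is rich, has nice ends, and satisfies $\Phi\le\theta$ have volume at most $CT^C\theta^c$.*

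**Proof.** For a word $\Sigma=(a_1,\dots,a_k)$, let $\mathcal I_\Sigma$ be the Zariski closure of the set of pairs $(V_0,h_k\cdots h_1V_0)$, where $h_j$ is any reflection with normal in $L_{a_j}$. This variety is irreducible. Write $d+\Delta(\Sigma)$ for its dimension.

The variety $\mathcal I_{\Sigma a}$ contains $\mathcal I_\Sigma$ and is determined by $\mathcal I_\Sigma$ and $a$. Call the letter $a$ *essential* if it increases the dimension. Otherwise $\mathcal I_{\Sigma a}=\mathcal I_\Sigma$, and this variety is invariant under $O(L_a)$ acting on the second factor. So only finitely many varieties occur. By (F3), a rich word has $\Delta=d-1$.

Consider a smooth point $(V_0,V)$ of $\mathcal I_\Sigma$ at which the first projection is a submersion. Let $\Pi$ be the orthogonal projection onto the tangent space of the fiber, and $\Pi'$ the one onto $L_a\cap V^\perp$. Let $\phi(V_0,V)$ be the $\Delta(\Sigma a)$-th largest eigenvalue of $\Pi+\Pi'$, and put $\phi=0$ at all other points. The map that applies one more reflection has generic rank $d+\Delta(\Sigma a)$. Where that reflection moves $V$, its rank is $d+\operatorname{rank}(\Pi+\Pi')$. Hence (F4) applies to $\phi$.

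Let $H_t=\partial v_t/\partial q_t$, the derivative being taken at fixed $v_0$. Then $\langle H_t\alpha,\alpha\rangle$ is the least energy on $[0,t]$ of a field with $J(t)=\alpha$. A collision adds $E^*E\ge c\kappa\Pi'$ to $H$. A flight of duration $t$ changes an eigenvalue $b$ to $b/(1+tb)$. If $H_t$ has $\Delta$ eigenvalues at least $b$, then $\mathcal E$ has $d+\Delta$ eigenvalues at least $c/(T+1/b)$, because $|J(0)-J(t)|^2\le T\mathcal E$.

Let $\epsilon\le1/T$. Discard the orbits with an $\epsilon$-visit or with some $\kappa_j\le\epsilon$, which have volume $O(T\epsilon)$. We claim that, outside a further set of volume $O(\epsilon)$, the form $H_t$ always has $\Delta(\Sigma)$ eigenvalues at least $\epsilon^C$, where $\Sigma$ is the word up to time $t$. We argue by induction on the essential collisions. Flights and other collisions preserve the claim.

Choose $t\in c\epsilon\mathbb Z$ in the middle of the flight preceding an essential collision. The segment $[0,t]$ is $\epsilon^C$-regular. The map $\zeta\mapsto(v_0,v_t)$ takes values in $\mathcal I_\Sigma$, and its differential is $\mathcal E$, up to isometries. So it has $\dim\mathcal I_\Sigma$ singular values at least $\epsilon^C$. Its second derivatives are at most $\epsilon^{-C}$.

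Slice a box of radius $\epsilon^C$ by planes parallel to the corresponding singular directions. The map is injective on each slice. By the area formula, the fraction of the box mapped into $A\subset\mathcal I_\Sigma$ is at most $\epsilon^{-C}$ times the measure of $A$. By (F4) and (V), we have $\phi(v_0,v_t)\ge\epsilon^{C'}$ outside a set of volume $O(\epsilon)$, even after summing over $t$.

At the remaining points the range of $H_t$ lies in the tangent space of the fiber, and so equals it. Hence $H_t+E^*E\ge\epsilon^C(\Pi+\Pi')$, which completes the induction.

For a rich word we obtain $\Phi\ge\epsilon^C$. Take for $\epsilon$ a small power of $\theta$. ∎

**Corollary 4.3.** *Let $\theta\le\lambda$. Let $\mathcal N$ consist of the points whose segment $[0,T]$ is rich, has nice ends, and can be deformed to one with $\Phi\le\theta$, through true segments with the same collision sequence and with endpoints moving by at most $\lambda$. Then*
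$$
\mathrm{vol}(\mathcal N)\le CT^C\big(\theta^c+\lambda\log^C(1/\theta)\big).
$$

**Proof.** The segments that are not $\ell$-regular have volume at most $CT^C\ell$. Fix a dyadic $\ell\ge C\lambda$, and consider the segments that are $\ell$-regular but not $2\ell$-regular. By Lemma 3.3, the union of their boxes also has volume at most $CT^C\ell$.

On each enlarged box, approximate $\Phi$ to within $\theta$ by its Taylor polynomial of degree $C\log(1/\theta)$. A point of $\mathcal N$ with $\Phi>4\theta$ lies within $C\lambda$ of the level $5\theta/2$ of that polynomial. By (F4), such points fill a fraction at most $C(\lambda/\ell)\log^C(1/\theta)$. Apply (V), sum over $\ell$, and use Key Lemma 4.2 on $\{\Phi\le4\theta\}$. ∎

**Definition 4.4.** A segment is *$L$-good* if it has nice ends and length at most $L$, is $L^{-1}$-regular, and every segment in its box of radius $c/L$ satisfies $\max|J|^2\le L\mathcal E(J)$ for all $J\perp v$.

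By (4.1) and Cauchy's estimate, an $\ell$-regular segment with nice ends and $\Phi\ge\theta$ is $C/(\ell\theta)$-good.

Suppose that $J\perp v$ vanishes at or after the end of an $L$-good segment starting at time $t'$. Then $-|J|'\ge|J|/L$ at $t'$. By convexity,
$$
|J(t)|\ge\big(1+(t'-t)/L\big)|J(t')|\qquad(t\le t'). \tag{4.5}
$$

## 5. Singular Orbits Are Hyperbolic

In this section $\lessapprox$ means inequality up to a factor $C\log^C(1/s)$. A *later* visit of a ray is one other than the visit from which it issues.

The flux bound for small $\kappa$ gives
$$
\pi_\ell\{\text{the first }T\text{ time units contribute more than }\ell^{-0.95}\text{ to }W\}\le CT^3\ell^{1/5}\qquad(T\ge1). \tag{5.1}
$$

**Lemma 5.2.** *Let $h(s,T)$ be the mass of the rays of $\mathcal R_s$ with a later $s$-visit before time $T$. There are $A,\eta>0$ such that $h(s,T)\le CT^As^\eta$ for $T\ge1/2$.*

**Proof.** End each ray at its first later $s$-visit. This assignment is injective. After discarding mass $O(s^{\gamma/4})$, we may assume that both ends are $s^{-\gamma/4}$-simple.

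First let $T\le1$. By (5.1) we may assume $W\le s^{-0.95}$. There are boundedly many collision sequences. For each of them, the proof of Lemma 3.4 applies to boxes of phantom segments of radius $cs^{0.95}$. So $h(s,1)\le Cs^c$.

Now let $T>1$. The segments that are $\sqrt s$-regular have mass $O(\sqrt s)$, by Lemma 3.4. Sort the others by the largest dyadic $\ell\in[s,\sqrt s]$ for which they are $\ell$-regular, with $\ell=s$ if there is none. Each class has mass at most $C(s/\ell)\pi_\ell(E^*)$.

A segment of $E^*$ has either $W\ge c/\ell$ or an intermediate $C\ell$-visit. Such a visit occurs within time $0.6T$ of one of the two ends. By Lemma 3.3 the two ends are consecutive visits at a smaller scale, so each determines the other. Using time reversal for the terminal end, we obtain
$$
h(s,T)\le Cs^c+C\sum_{\ell}\frac s\ell\Big(h(C\ell,0.6T)+T^3\ell^{1/5}\Big).
$$
Choose $\eta$ small, and then $A$ so large that the factor $0.6^A$ absorbs the constant in front of the sum. The claim follows by induction on $\log T$. ∎

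**Lemma 5.3.** *Let $s\le\ell_0$, $T\ge1$, and $\mathcal D\subset\mathbf M$. Suppose that*

*(i) the points entering $\mathcal D$ within time one have measure at most $\epsilon$;*

*(ii) for $s\le\ell\le C\ell_0$, the $\ell$-visits beginning in $\mathcal D$ have flux at most $\epsilon\ell$.*

*On each ray of a set $E\subset\mathcal R_s$ choose an initial segment with a nice end. Assume that after time $T$ it stays in $\mathcal D$, as does every segment with the same collision sequence whose collision times differ from its own by less than one. Then the rays whose segment is not $\ell_0$-regular have mass $\lessapprox\epsilon^{1/5}+T^C\ell_0^c$.*

**Proof.** Discard the rays that are not $\ell_0^{-\gamma/2}$-simple, and sort the others by their regularity scale $\ell$, as above. By Lemma 3.4 it is enough to bound $\pi_\ell(E^*)$. Each segment of $E^*$ has a later $C\ell$-visit or has $W\ge c/\ell$.

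In the first case consider the first such visit. Lemma 5.2 applies if it occurs before $T$, and (ii) applies otherwise.

The segments without such a visit do not overlap along orbits. Apart from the exception (5.1), each collects weight $c/\ell$ inside $\mathcal D$. By (i), (F1) and Hölder's inequality, the mean weight collected in $\mathcal D$ per unit time is $O(\epsilon^{1/5})$. So these segments have flux $O(\ell\epsilon^{1/5})$. ∎

**Lemma 5.4.** *The orbits whose collision graph on $[0,L]$ is disconnected have $\mu$-measure and $\pi_s$-mass at most $CL^{-c}$.*

**Proof.** Fix a splitting of the balls into two groups. Let $Z$ and $V$ be the relative position and velocity of their centers of mass. Until the groups collide, their internal motion does not depend on $(Z,V)$.

Discard the rays that are not $\sqrt L$-simple. In every case the measure is dominated by a mixture of measures for which the internal motion is fixed, $V$ has bounded density, and $Z=Z(V)$ is $C\sqrt L$-Lipschitz.

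- For $\mu$, and for tangencies within a group, fix $Z$.
- For corners, dominate the flux by $s^{-1}\mathrm{vol}$ on a $Cs$-neighborhood of the corner, and fix $Z$.
- For a tangency between the groups, use the coordinates in the proof of Lemma 2.2. Choose $\mathsf n\perp P_av$ locally as a Lipschitz function of $V$. It determines $Z$.

Two given balls from different groups have relative position $Z(V)+tV+y(t)$, with $y$ independent of $V$. This vector must stay at distance at least $2r$ from $\mathbb Z^\nu$. So for $C\sqrt L\le t\le L/2$, every cube of side $C/t$ contains a cube of side $c/t$ of excluded values of $V$. Apply this along a geometric progression of times. ∎

**Main Lemma 5.5.** *The orbits without an $L$-good segment in $[0,L]$ have $\mu$-measure at most $CL^{-c}$. For $s\le1/L$ their $\pi_s$-mass is $\lessapprox L^{-c}$.*

**Proof.** It is enough to find an $L^C$-good segment in $[0,L^C]$, assuming $s\le L^{-C}$. For $\mu$ this follows from invariance, Lemma 5.4 and Key Lemma 4.2. For rays there are three steps.

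*A rich segment occurs.* Let $\mathcal D$ be the set of points whose past of length $L$ has a disconnected graph. By Lemma 5.4 and time reversal, Lemma 5.3 applies with $\epsilon=CL^{-c}$, $T=3L$ and $\ell_0=L^{-C}$.

If a ray has a disconnected graph on $[L,3/\ell_0]$, end it near time $2/\ell_0$. This segment is too long to be $\ell_0$-regular. So such rays have mass $\lessapprox L^{-c}$. Repeat this $d-1$ times and rename the parameter. We find that $[10,L]$ is rich outside mass $\lessapprox L^{-c}$, whenever $s\le1/L$.

*A short rich segment occurs late.* Now let $\mathcal D$ be the set of points whose past $[-L,-5]$ is not rich. By the first step, Lemma 5.3 applies with $\epsilon\lessapprox L^{-c}$. Take $T=L^{C_1}$ and $\ell=\ell_0=T^{-C_2}$, with $C_1$ and $C_2$ large.

Let $t\ge T$ be the first moment for which $[t-L-1,t-4]$ is rich. End the ray at a nice moment in $[t-3,t-2]$, or near $2/\ell$ if that comes earlier. Outside mass $\lessapprox L^{-c}$ the resulting segment is $\ell$-regular. It then has length at least $T-3$, and it ends with a rich window of length at most $L+10$.

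*This window is rarely degenerate.* Let $\theta=\ell^{C_3}$. Let $E$ consist of those remaining rays on which every segment in $[0,3/\ell]$ with nice ends has $\Phi\le\theta$.

Fix $x\in E$, and a point of $E$ in its enlarged box. Vary $\zeta_0$, keeping $\zeta_1$ fixed. By convexity, the final window moves by at most $\lambda=C\ell L/T$. So on this entire fiber the window and its small backward time shifts belong to sets $\mathcal N$ of Corollary 4.3. We may take the durations of the windows in $c_0\mathbb Z$.

Let $Y$ be the union of these fibers. By Lemma 3.3 their segments do not overlap along orbits. So, for $C_1$ and $C_3$ large,
$$
\pi_\ell(Y)\le CL^C\big(\theta^c+\lambda\log^CL\big)/\ell\le C/L^2 .
$$
In each enlarged box, the fraction filled by $E$ is at most $Cs/\ell$ times the fraction filled by $Y$. By (V), the boxes in which the latter is below $1/L$ contribute $O(1/L)$ to $\pi_s(E)$. For the other boxes, select a disjoint subfamily of the enlargements. Their total volume is at most $L\,\mathrm{vol}(Y)$, so they contribute $O(L\pi_\ell(Y))$. Thus $\pi_s(E)\le C/L$.

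Finally, Lemma 5.3 with $\mathcal D=\emptyset$ shows that most rays are $\ell^C$-regular up to time $4/\ell$. A segment with $\Phi>\theta$ is then $L^C$-good. ∎

**Fronts.** The *stable front* of life $T$ through a point is obtained by moving only the initial end of its segment $[0,T]$. The common endpoint is the *focus*. The front is a graph $v=V(q)$, and by Cauchy's estimate
$$
\nabla V=-B,\qquad\|B\|\le C/\tau,\qquad|\nabla^2V|\le CW/\tau. \tag{5.6}
$$
Run its orbits at unit speed, synchronized to reach the focus together. The front *contracts to $\vartheta$* if they are $\vartheta$-close in phase space during a time interval of length $c_0$. Unstable fronts are defined by time reversal.

**Lemma 5.7.** *For every $k$, the rays of $\mathcal R_\rho$ outside a set of mass $C_k\rho^c$ have a stable front of true segments, of radius $c\rho$ and with $W\le1/\rho$, which contracts to $\rho^k$. The exponent $c$ does not depend on $k$.*

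**Proof.** Let $L=\rho^{-\gamma_1}$, with $\gamma_1$ small, and let $T=L^2$. Retain the rays with an $L$-good segment in $[0,L]$ and no later $\rho$-visit before $3T$. Let $t_0=0$, and let $t_i$ be the earliest end of an $L$-good segment starting after $t_{i-1}+T$. Put the focus at $t_n$, where $n=\lceil k/\gamma_1\rceil+2$.

Retained rays on one orbit are at least $3T$ apart, and each is followed by a good segment. So the chosen segments overlap with multiplicity at most $n+2$.

During $[t_{i-1}+2T,t_i)$, the preceding $2L$ time units contain no good segment. By Main Lemma 5.5, this property defines a set $\mathcal D$ satisfying (i) of Lemma 5.3, and (ii) at scale $\rho$, with $\epsilon=CL^{-c}$. Counting fluxes, we may therefore discard, at a cost $C_k\rho^c$, the segments with any of the following:

- a later $\rho$-visit before $t_1$;
- a later $(\rho/L)$-visit;
- a collision with $\kappa\le\rho^{0.55}$;
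- weight more than $1/(2\rho)$ collected in $\mathcal D$.

The remaining segments have $W\le1/\rho$.

As long as the front consists of true segments, (4.5) reduces its width by a factor $L$ between $t_{i-1}$ and $t_i$. Apply Lemma 3.3 on $[0,t_1]$ at scale $\rho$, and on $[t_1,t_n]$ at scale $\rho/L$. By continuation, the whole front consists of true segments. ∎

## 6. From Mixing to Almost Invariant Functions

Write $U^t\varphi=\varphi\circ S^{-t}$. From now on, unmarked norms of functions are $L^2$ norms.

**Lemma 6.1.** *Outside a set of volume $CT^{-c}$, a point has stable and unstable fronts of life $T+1$ and radius $T^{-C}$, with $W,\tau^{-1}\le T^C$. From time $\sqrt T$ on, their synchronized orbits are $e^{-T^c}$-close, except at moments that close to a collision.*

**Proof.** Regularity follows from Lemma 2.2 and the flux bound for small $\kappa$. Put $L=T^{1/8}$. By Main Lemma 5.5 and Markov's inequality, outside a set of volume $CT^{-c}$, half of the windows $[3Lj,3Lj+L]\subset[0,\sqrt T/2]$ contain a good segment. Apply (4.5) to each of them. ∎

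Let the fronts of $z$ have slopes $B^u$ and $-B^s$. Let $x$ lie on the unstable front over $q$, and $y$ on the stable front over $q'$, both within distance $\rho$ of $q(z)$. The matrix $\mathcal J$ from focus to focus factors as $\mathcal J^s(B^u+B^s)\mathcal J^u$. So (2.1) and Key Lemma 3.1(b) give
$$
dx\,dy=(1+O(W\rho))\det(B^u+B^s)\,dz\,dq\,dq'. \tag{6.2}
$$
The difference of the two graphs is strongly monotone. Hence two such fronts meet at most once, and they do meet if they pass close enough. By (6.2), if $(x,y)$ has polynomially bounded density, then so does the intersection point.

Put $M=\sqrt T$ and $\lambda=T^{-C_0}$, with $C_0$ large. Let $P$ be convolution on the torus times the sphere, restricted to $\mathbf M$, with a smooth, nonnegative, positive definite kernel of mass one and width $\lambda$. Thus $0\le P\le1$. Let $\mathcal C$ be the average of $U^s$ over $|s|\le\sqrt\lambda$.

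**Lemma 6.3.** *If $\varphi,\psi$ are bounded by one and $C/\lambda$-Lipschitz, and $s,t\in[2M,T]$, then*
$$
|\langle U^t\mathcal C\varphi,(1-P^2)U^{-s}\mathcal C\psi\rangle|\le CT^{-c}.
$$

**Proof.** Extend $F=U^t\mathcal C\varphi$ and $G=U^{-s}\mathcal C\psi$ homogeneously. Multiply the kernel of $P^2$ by a kernel of width $\lambda$ in the speed, obtaining a normalized kernel $k(x,y)$.

Take $z$ as in Lemma 6.1 and $\rho=\lambda T^C$. Both functions are $C\lambda^{-1/2}$-Lipschitz along the flow, so contraction gives $F(x)G(y)=F(z)G(z)+O(\rho/\sqrt\lambda)$. Moreover,
$$
x-y=\big(q-q',\ B^u(q-q(z))+B^s(q'-q(z))\big)+O(T^C\rho^2).
$$
The linear part has determinant $\det(B^u+B^s)$, and its inverse has norm at most $T^C$. Therefore
$$
\iint k(x,y)\det(B^u+B^s)\,dq\,dq'=1+O(T^C\lambda).
$$
The map $(z,q,q')\mapsto(x,y)$ is injective. By (6.2), its image carries all but $O(T^{-c})$ of the mass of $k$. Hence $\iint kF(x)G(y)=\int FG+O(T^{-c})$. ∎

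**Proposition 6.4.** *Let $\|\varphi\|_{C^2}\le1$, let $\varphi$ vanish near $\partial\mathbf Q$, and put $g_t=PU^t\varphi$. For large $T$ there is $t_1$ such that, with $\delta=T^{-c}$,*
$$
\|g_T\|\le\|g_{t_1}\|+\delta,\qquad\|U^sg_{t_1}-g_{t_1}\|\le\delta\quad(|s|\le1).
$$

**Proof.** Apply Lemma 6.3 with $\psi=P\psi_0$, for arbitrary bounded $\psi_0$. It gives, with $\epsilon=T^{-c}$,
$$
\|g_{t+s}-PU^s\mathcal CPg_t\|\le\epsilon\qquad(s,t\in[2M,T]).
$$
In particular $\|g_{t+s}\|\le\|g_t\|+\epsilon$.

By the pigeonhole principle, there is $t_0\in[2M,T/2]$ with $\|g_{t_0+10M}\|\ge\|g_{t_0}\|-\epsilon$. Put $h=\mathcal CPg_{t_0}$. For $2M\le s\le8M$ we get $\|PU^sh\|\ge\|U^sh\|-3\epsilon$. Since $0\le P\le1$, it follows that $\|U^sh-g_{t_0+s}\|\le C\sqrt\epsilon$. With $t_1=t_0+5M$, we conclude that
$$
\|U^sg_t-g_{t+s}\|\le C\sqrt\epsilon\qquad(|t-t_1|\le2,\ |s|\le M). \tag{6.5}
$$

It remains to show that $\partial_tg_t$ is small. Note that $\partial_tg_t$ and $\partial_t^2g_t$ are bounded. Let $T'$ be a small power of $1/\epsilon$, and put
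$$
\mathsf e(x)=\lambda+\int_{|s|\le5T'}\sup_{|t-t_1|\le2}|g_{t+s}(S^sx)-g_t(x)|\,ds .
$$
By (6.5), $\int\mathsf e\le CT'\epsilon^{1/4}$.

Use the fronts given by Lemma 6.1 for $T'$. Let $z$ lie on the unstable front of $x$ and on the stable front of $y$. Let $l^u(q)$ and $l^s(q)$ be the lengths from $q$ to the two foci, normalized to vanish at $q(x)$ and $q(y)$. Their sum is convex and has its minimum at $q(z)$. Call this minimum $-\Delta_1$. Following the two fronts until they have contracted, we find
$$
|g_t(x)-g_{t-\Delta_1}(y)|\le C(\mathsf e(x)+\mathsf e(y)+\mathsf e(z)).
$$
Interchanging $x$ and $y$ gives a second such inequality, with a number $\Delta_2$.

Take $\rho=T'^{-C'}$, with $C'$ large. Choose $x$ uniformly, and $y$ at random with $|q(x)-q(y)|\le\rho^3$ and $|v(x)-v(y)|\le C\rho$, the angle between the velocities being comparable to $\rho$. At $q(x)$, the function $l^u+l^s$ is $O(\rho^3)$ and its gradient is comparable to $\rho$. Hence
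$$
\rho^2T'^{-C}\le\Delta_1,\Delta_2\le\rho^2T'^C .
$$
The two shifts have the same sign, so they cannot cancel. All the points involved have densities at most $\rho^{-C}$. Taylor's formula applied to $g_t(x)-g_{t-\Delta_1-\Delta_2}(x)$ gives
$$
\|\partial_tg_t\|_1\le CT'^{-c}+\rho^2T'^C+\rho^{-C}\epsilon^{1/4}\le T^{-c}\qquad(|t-t_1|\le1).
$$
Together with (6.5), this proves the proposition. ∎

We shall deduce the theorem from the following statement, whose proof occupies the rest of the paper.

**Proposition 6.6.** *Fix $A$. Suppose that $|g|\le1$, that $g$ is $\delta^{-A}$-Lipschitz, and that $\|U^sg-g\|\le\delta$ for $|s|\le1$. Then $\|g-\int g\,d\mu\|\le C\delta^c$.*

## 7. Almost Invariant Functions Are Regular

Put $f=\int_0^1U^sg\,ds$, extended homogeneously, and let $X$ be the derivative along the flow. Then $Xf$ is bounded, and $\|Xf\|+\|f-g\|\le C\delta$. If $x$ and $z$ lie on a front of life $T$ which contracts to $\delta^{A+1}$, then
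$$
|f(x)-f(z)|\le\mathsf e(x)+\mathsf e(z),\qquad\int\mathsf e\le CT\delta. \tag{7.1}
$$
Here $\mathsf e(x)=C\delta+C\int_{|t|\le CT}(|Xf|+|f-g|)(S^tx)\,dt$.

A scale is *admissible* if it lies in $[\delta^{c_1},\delta^{c_2}]$. Here $c_1$ is a small constant, and $c_2>0$ is fixed but as small as we please. Multiplicative constants may depend on $A$ and $c_2$. The exponents in this section do not.

**Lemma 7.2.** *For admissible $\lambda$ and $|h|\le\lambda$, we have $\int|f(x+h)-f(x)|\,dx\le C\lambda^c$.*

**Proof.** Apply Lemma 6.1 with $T=\lambda^{-c}$. For all but a fraction $C\lambda^c$ of the pairs at distance at most $2\lambda$, the unstable front of one point meets the stable front of the other. By (6.2) and (7.1), the mean of $|f(x)-f(y)|$ over these pairs is at most $\delta\lambda^{-C}$. The triangle inequality gives the claim for each $h$. ∎

Up to a mean error $C\delta/s$, the function $f$ is constant on the initial part of a ray of $\mathcal R_s$. So we may regard it as a function of $(\omega,p)$.

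**Key Lemma 7.3.** *For admissible $\lambda$ there is a $C\lambda^{-2}$-Lipschitz function $F_\lambda(\omega)$ such that $\int|f-F_\lambda|\,d\pi_s\le C\lambda^c$ for all admissible $s\le\lambda$. The same holds for incoming rays.*

**Proof.** By time reversal it is enough to treat incoming rays. Take nested dyadic partitions of the manifold of singular points. We first show that the mean oscillation of $f$ on the sets (cell of size $s$)$\times\{|p|\le cs\}$ is $O(s^c)$.

Let $x,y$ be independent rays in such a set. Put $L=s^{-\gamma_2}$ and $\rho=sL^{C'}$, with $C'$ large and then $\gamma_2$ small. We may assume that the passage is $L$-simple. By Lemma 5.7 and Main Lemma 5.5, outside probability $s^c$ both rays have unstable fronts of radius $c\rho$ which contract to $\delta^{A+1}$ and satisfy $c/L\le B_x,B_y\le CL$ on $v^\perp$.

Describe lines near a singular line of the cell by their transversal position and direction $(\alpha,\beta)$ at the singular point. Up to quadratic terms, $p=\langle\mathsf n,\alpha\rangle$. The coordinates of $x$ and $y$ are $O(L^Cs)$.

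On the side $p>0$, the passage sends incoming lines to outgoing lines by a map $\Psi$. At a tangency $\Psi$ is the identity. At a corner it is a fixed composition of reflections. In both cases it extends smoothly across $p=0$, preserves flux, and has $C^2$ norm at most $L^C$. Its unfolded differential is $(\alpha,\beta)\mapsto(\alpha,\beta+R\alpha)$, with $R\ge0$.

Choose a line $z$ at random within distance $s$ of $(0,Hs\mathsf n)$, where $H=L^{C''}$. By Lemma 5.7, outside probability $s^c$ the outgoing ray $\Psi z$ has a contracting stable front of radius $c\rho$. Pull it back by $\Psi$. This gives a front through $z$ of slope $-B'$, with $0\le B'\le L^C$. By (5.6) it meets the front of $x$ at a line satisfying
$$
\alpha=Hs\,(B_x+B')^{-1}\mathsf n+O(L^Cs),
$$
where the error does not depend on $H$ once $C'$ is large.

The matrix $(B_x+B')^{-1}$ is positive and at least $L^{-C}$. So for large $C''$ the intersection has $p\ge s$. It is therefore a true orbit, lying on the front of $x$ before the passage and on that of $\Psi z$ after it.

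To bound its density, represent $x$ and $z$ by random phase points whose speeds differ by at most $s^2$, and take the lives in $c\mathbb Z$. The lives are $O(1/\rho)$, so the speeds on the two fronts agree after a longitudinal shift $O(L^Cs)$. Now (6.2) bounds the density by $s^{-C}$. By (7.1), $f(x)$ and $f(\Psi z)$ differ by $\delta s^{-C}$ in the mean. The same holds for $y$, and the oscillation bound follows.

The cell averages at scales $s$ and $2s$ thus differ by $O(s^c)$ in $L^1$. Sum over the scales up to $\lambda$, and mollify the resulting step function at scale $\lambda^2$. ∎

**Corollary 7.4.** *Let $\delta^{c_1}\le s\le1$, and let $\mathcal Z$ be one of the sets*
$$
\{d_a\le s\},\qquad\{d_a\le s,\ d_b\le s'\}\ \ (s\le s'\le1),\qquad\{d_a\le s,\ |\kappa_a|\le s'\}\ \ (\sqrt s\le s'\le1).
$$
*Put $s'=1$ in the first case. Let $\lambda$ be admissible and $|h|\le\min(Cs,\lambda)$. Then*
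$$
\int_{\mathcal Z\cap\{q+h\in\mathbf Q\}}|f(q+h,v+k)-f(q,v)|\le C\lambda^css',
$$
*both for $k=0$ and on average over $|k|\le\lambda$.*

*For admissible $s$, on the first set and on the second with $s'=s$, we also have $\int_{\mathcal Z}|f(q,h_av)-f(q,v)|\le Cs^c\,ss'$.*

**Proof.** Throughout, $L$ is a sufficiently small power of $1/\lambda$.

On the first set, discard the points with $|\kappa_a|\le1/L$ or with another cylinder within $1/L$. Let the others fly away from $C_a$, forward or backward, for a random time of order $c/L$. The resulting density is at most $L^C$, and Lemma 7.2 applies. This also settles the other two sets when $s'\ge\lambda^{c_3}$, with $c_3$ small.

Let $s'<\lambda^{c_3}$. Apart from a fraction $O(1/L)$, the points of $\mathcal Z$ leave along simple rays. Put $s''=s'$ for the second set and $s''=s'^2$ for the third. The time spent in $\{d_a\le s\}$ is $O(Ls)$ in the second set, and $O(Ls/s')$ in the third after we discard $|\kappa_a|\le s'/L$. So the law of the rays is at most $L^C\pi_{L^Cs''}$. The same holds for the displaced points, with $s'$ replaced by $s'+\lambda$ in the third set when $k$ is averaged.

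We must check that the two rays have singular points within $L^C(s'+\lambda)$ of each other. This is clear at a tangency. In a flat wedge, a forward ray with direction $v$ can hit the vertex only if $-v$ belongs to the wedge. The wedge has angle less than $\pi$. So in at least one time direction the sequence of reflections does not depend on the position, and we use that direction. Now apply Key Lemma 7.3 at the scale $\lambda^{c_3/10}$.

For the last assertion, take $\lambda=Cs$. By what we have proved, $f$ is close in the mean to its averages on phase space balls of radius $Cs$. Consider the points with $d_a\le s/L^2$ and $\kappa_a\le-1/L$, at distance at least $s/2$ from the other cylinders. They fill a fraction $L^{-C}$ of all but a fraction $O(1/L)$ of the incoming balls. Within time $2s/L$ they undergo exactly one reflection, and $f$ hardly changes. This compares the averages at $v$ and $h_av$. ∎

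## 8. Fast Oscillations Escape

From now on we multiply $f$ by a fixed smooth bump function of $|v|$, supported in $[1,2]$, and extend it by zero outside $\mathbf Q$. Let $(\xi,y)$ be the Fourier variables dual to $(q,v)$.

Put $\Lambda=\delta^{c_4}$ and $K=\Lambda^\iota$. All scales below lie between $\Lambda^{-C_*}$ and $\Lambda^{C_*}$. We choose $C_*$ large, then $\iota$ small, and finally $c_4$ small. The exponents in the expressions $K^C$ and $\Lambda^{-c}$ do not depend on $\iota$. A term is *negligible* if it is smaller than any power of $1/\Lambda$ that we need. In particular, terms containing a factor $\delta$ are negligible.

**Main Lemma 8.1.** *Let $\phi(q)$ be supported in $\mathbf Q$ at distance at least $s$ from $\partial\mathbf Q$, with $|\nabla^k\phi|\le C_ks^{-k}$. Let $R\ge K^{10}/s$ and $\Lambda'\ge\Lambda$. Let $\Pi$ be the Fourier projection onto*
$$
\{\Lambda'\le|y|\le10\Lambda',\quad|\langle\xi,y\rangle|\ge R|y|,\quad|\xi|\le\Lambda^{C_*}\}.
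$$
*Then $\|\Pi(\phi f)\|^2\le K^C\Lambda^{-c}\Lambda'R^{-2}$.*

**Proof.** By time reversal we may assume $\langle\xi,y\rangle\le-R|y|$. We estimate $\langle f,G\rangle$ for $G=\phi\chi\Pi G_0$, where $\|G_0\|=1$ and $\chi(|v|)$ is a cutoff equal to one on $[1,2]$. The idea is to transport $G$ forward and absorb it near the singularities.

*Absorption.* Put $\sigma=K^8/R$, so that $s\ge K^2\sigma$, and let
$$
\Gamma=\sigma+K\sum_ae^{-d_a/\sigma}\Big[(\sigma+\kappa_a^2)^{-1/2}+K\sum_{b\ne a}(\sigma+d_b)^{-1}\Big].
$$
Let $\bar f$ be $f$ mollified in $v$ at scale $\Lambda^{-1/2}$. A dyadic decomposition, Lemma 7.2 and Corollary 7.4 give
$$
\int\Gamma|f-\bar f|^2\le K^C\sigma\Lambda^{-c}. \tag{8.2}
$$
Put $T_t=e^{-t(X+\Gamma)}$ and $w=\int_0^\infty T_tG\,dt$, so that $(X+\Gamma)w=G$. Since $X$ is skew-adjoint,
$$
\|\Gamma^{1/2}w\|^2=\operatorname{Re}\langle G,w\rangle,\qquad
\langle f,G\rangle=-\langle Xf,w\rangle+\langle f-\bar f,\Gamma w\rangle+\langle\bar f,\Gamma w\rangle .
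$$
We shall show that $\langle T_tG,\Gamma\bar f\rangle$ is negligible for all $t$, and that $\langle T_tG,G\rangle$ is negligible for $t\ge K^4\Lambda'/R$. Then $\|\Gamma^{1/2}w\|^2\le CK^4\Lambda'/R$, and the lemma follows from (8.2) and the Cauchy–Schwarz inequality.

Expand $\Pi G_0$ into plane waves, at a polynomial cost. Both statements then follow from this claim.

*Claim.* Let $G=\phi\chi\,e^{i\langle\xi,q\rangle+i\langle y,v\rangle}$, and let $|\nabla_v^kh|\le C_km^k$ for all $k$, where $m\ge1$. If $K^3m\le Rt+|y|$, then $\langle T_tG,h\rangle$ and $\langle T_tG,\Gamma h\rangle$ are negligible.

*Surviving orbits.* The integrand contains the factor $e^{-I}$, where $I=\int_0^t\Gamma$ along the orbit. With negligible error we may insert a smooth cutoff to $I\le c_5K$, with $c_5$ small. Then $t\le K/\sigma$.

Consider a moment at which $d_a\le C\sigma$, and follow the orbit backward. Integration over a time $c\sigma$ shows that $d_b\ge K\sigma$ for $b\ne a$. So no other collision interrupts the passage near $C_a$. Integration over the time $\sigma/(|\kappa_a|+\sqrt\sigma)$ now shows that
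$$
|\kappa_a|\ge\sqrt\sigma,\quad d_b\ge K\sigma/|\kappa_a|\quad\text{whenever }d_a\le\sigma;\qquad\sum_j\kappa_j^{-2}\le1/\sigma. \tag{8.3}
$$
Moreover,
$$
t(|\kappa_a|+\sqrt\sigma)\ge\sigma\quad\text{whenever }d_a\le\sqrt K\sigma. \tag{8.4}
$$
Otherwise $d_a$ would stay below $2\sqrt K\sigma$ back to the start, or to a collision with another cylinder. Both are impossible.

Thus $W'\le C/\sigma$, and Key Lemma 3.1 allows us to move the initial end by $c\sigma$. At the moments in (8.4), the velocity changes by a small multiple of $|\kappa_a|+\sqrt\sigma$. By (8.3) no tangency or corner can appear, so the perturbed segments are true.

*Oscillation.* For each collision sequence, use the endpoints $(q,q')$ as variables. Let $V$ and $V'$ be the initial and final velocities. Fix $q'$, and move $q$ in the direction $e=y/|y|$. The phase $\langle\xi,q\rangle+\langle y,V\rangle$ has derivative
$$
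\langle\xi,e\rangle-|y|\langle Be,e\rangle\le-R-|y|/t .
$$
By Key Lemma 3.1(c), this derivative changes by at most a factor two on a complex disc of radius $c\sigma$.

Each differentiation of the amplitude costs at most $K^2(\sigma^{-1}+m/t)$. We check the factors.

- For $|\det\mathcal J|^{-1}$, use Key Lemma 3.1(b).
- A term of $\Gamma$ with $d_a\ge\sqrt K\sigma$ is negligible with all its derivatives. In the other terms, by (8.3) and (8.4), the perturbation changes $d_a$ by $O(\sigma)$, and changes $\sigma+\kappa_a^2$ and $\sigma+d_b$ by small relative amounts. This remains true on the intervals of length $O(\sigma/\kappa_j)$ by which the collision times move. Cauchy's estimate and the chain rule give $|\partial_e^kI|\le C_kK\sigma^{-k}$, and a corresponding relative bound for $\Gamma(q',V')$.
- By convexity, $|\partial_eV'|\le1/t$ for real displacements. The function $t\,\partial_eV'$ is polynomially bounded on the complex disc. Interpolation gives $|\partial_e^kV'|\le C_kK\sigma^{1-k}/t$. This handles $h(q',V')$ and $\chi(|V|)=\chi(|V'|)$.

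For $t\le\sigma$ there are no collisions, and the required bounds are immediate.

The cutoff on $I$ removes all boundary terms. So each integration by parts in the direction $e$ gains a factor $1/K$. By (2.1), the integrals of $|\det\mathcal J|^{-1}$, summed over all collision sequences, are bounded. This proves the claim. ∎

Let $\mathcal A$ be a smooth radial multiplier in $y$, equal to one for $|y|\le3\Lambda$ and to zero for $|y|\ge4\Lambda$. Regard $f_1=\mathcal Af$ as a function of $q$ with values in $L^2(dv)$. Put
$$
\mathcal O(s)=s^{-d}\iint\|f_1(q)-f_1(q')\|^2\,dq\,dq',
$$
where the integral is over $q,q'\in\mathbf Q$ with $|q-q'|\le s$ and $\operatorname{dist}(q,\partial\mathbf Q)\le s$.

**Lemma 8.5.** *Fix $C'$. If $C_*$ is large enough, then $\mathcal O(s)\le K^C\Lambda^{1-c}s^2$ for $\Lambda^{-C'}\le s\le1$.*

**Proof.** For $s\ge\Lambda^{-1/2}$ use $\mathcal O(s)\le Cs$. For $K^{-20}\Lambda^{-1}\le s\le\Lambda^{-1/2}$ use Corollary 7.4.

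Let $s$ be smaller. By (1.1), finitely many patches cover $\partial\mathbf Q$, each with a fixed inward cone. On a patch, let $\psi_s$ be a smooth averaging kernel of width $s$, sampling inside that cone, with sufficiently many vanishing moments. We show that, on the layer $\{d_a\le s\}$,
$$
\|f_1-\psi_s*f_1\|^2\le K^C\Lambda^{1-c}s^2. \tag{8.6}
$$
This is enough. Indeed, $\nabla\psi_{s'}*f_1$ is bounded by $1/s'$ times the mean oscillation of $f_1$ at scale $Cs'$. So (8.6) gives
$$
\mathcal O(s)\le C(s/s')^3\mathcal O(Cs')+K^C\Lambda^{1-c}s'^2\qquad(s'\ge Cs).
$$
Take for $s'/s$ a large constant and iterate.

To prove (8.6), pair $f-\psi_s*f$ with $h=\mathcal Ah_0$, where $h_0$ has norm one and is supported in the layer. Bernstein's inequality bounds the squared norm of $h$ on $\{|\kappa_a|\le\kappa\}$ by $C\Lambda\kappa$. By Corollary 7.4, the regions $\{d_b\le K^{15}\Lambda s\}$ and $\{|\kappa_a|\le K^{15}\sqrt s\}$ therefore contribute acceptable amounts.

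Cut off in the speed, and split the rest smoothly into pieces $h_\kappa$ on which $\kappa_a$ has one sign and dyadic size $\kappa$. Put $\Lambda_\kappa=\max(\Lambda,1/\kappa)$. Then $\|h_\kappa\|^2\le C\Lambda/\Lambda_\kappa$, and the frequencies $|y|\ge K\Lambda_\kappa$ of $h_\kappa$ are negligible. For $\kappa\le1/\Lambda$ we also remove the region $\{d_b\le K^{15}s/\kappa\}$, which has volume at most $K^Cs^2$.

We now pair $f$ with $G=h_\kappa-\check\psi_s*h_\kappa$, where $\check\psi_s(z)=\psi_s(-z)$. By the vanishing moments, the frequencies $|\xi|\le1/(Ks)$ of $G$ are negligible. Transport $G$ away from $C_a$ for the time $t=K^{13}\Lambda_\kappa s$. This is a free flight, and it changes the pairing negligibly.

The transported function is supported at distance at least $K^{12}s$ from $\partial\mathbf Q$. Its part with $|\xi|\sim R$ has $|y|\sim tR$ and $|\langle\xi,y\rangle|\ge R|y|/2$. The frequencies above $\Lambda^{C_*}$ are handled by Lemma 7.2. For the others, Main Lemma 8.1 gives
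$$
|\langle f,G\rangle|^2\le K^C\Lambda^{-c}\|h_\kappa\|^2\sum_{R\ge1/(Ks)}\frac tR\le K^C\Lambda^{1-c}s^2 .
$$
Summing over $\kappa$ proves (8.6). ∎

## 9. The Energy Identity (Proof of the Theorem)

**Regularization.** Put $\epsilon=\Lambda^{-4}$. Let $k_\epsilon$ be a smooth radial probability kernel of radius $\epsilon$, and let $\Psi_a(q,v)=(q-2d_an_a,h_av)$. Put $G=k_\epsilon*f_1$ and $G_0=k_\epsilon*1_{\mathbf Q}$, and define
$$
u=\frac{G+\sum_aG\circ\Psi_a}{G_0+\sum_aG_0\circ\Psi_a},
$$
where the sums are over the $a$ with $d_a\le\epsilon$. Outside the boundary layer of width $\epsilon$ we have $u=G$. By the *corner region* we mean the union of the sets $\{d_a+d_b\le C\epsilon\}$.

**Lemma 9.1.**

*(a) Outside the corner region, $u(q,h_av)=u(q,v)$ on $\partial C_a$. In the layer outside that region, the part of $Xu$ with $|y|\le2\Lambda$ is $O(\Lambda)$ in $L^2(dv)$. Outside the layer that part is negligible.*

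*(b) The integral of $\|\nabla_qu\|$ over the corner region is $O(\epsilon^{1+c})$. Its integral over the part of $\partial\mathbf Q$ in that region is $O(\epsilon^c)$.*

*(c) The integral of $\|\nabla_qu\|^2$ over the layer of width $C\epsilon$ is at most $K^C\Lambda^{1-c}$.*

**Proof.** (a) The first statement holds by construction. The trace of $f$ on the boundary is reflection invariant, and so is that of $f_1$. Modulo frequencies $|y|\ge3\Lambda$,
$$
XG=k_\epsilon*(1_{\mathbf Q}Xf)+\int_{\partial\mathbf Q}k_\epsilon(q-z)\langle v,n(z)\rangle f_1(z,v)\,dz .
$$
Also $X(G\circ\Psi_a)=(XG)\circ\Psi_a+O(\Lambda)$.

Compare the boundary integrals at $(q,v)$ and at $\Psi_a(q,v)$. The squared distances to $z$ differ by $O(\epsilon^3)$. The normal velocities are opposite up to $O(\epsilon)$. The values of $f_1$ differ by $O(\Lambda\epsilon)$. So the two integrals cancel up to $O(\Lambda)$. The same computation shows that the denominator has a bounded gradient.

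(b) In the layer we have $\|\nabla_qu(q)\|\le C\epsilon^{-1}o(q)+C\Lambda$. Here $o(q)$ is the mean, over $q',q''\in\mathbf Q$ within $C\epsilon$ of $q$, of
$$
\|f_1(q')-f_1(q'')\|+\sum_{a:\,d_a(q)\le\epsilon}\|f_1(q')-f_1(q')\circ h_a\| .
$$
So (b) follows from Corollary 7.4.

(c) Lemma 8.5 controls the first term of $o$. For the second, let $F_s(z)$ be the mean of $f_1$ over the points of $\mathbf Q$ within $s$ of $z\in\partial C_a\cap\mathbf Q$. By Lemma 8.5,
$$
\int\|F_s-F_{s/2}\|^2dz\le K^C\Lambda^{1-c}s .
$$
At $s=\epsilon^C$, Corollary 7.4 gives $\int\|F_s-F_s\circ h_a\|^2dz\le\epsilon$. Summing over the intermediate scales, we find that the integral of $o^2$ over the layer is at most $K^C\Lambda^{1-c}\epsilon^2$. ∎

Let $\hat u(q,y)$ be the Fourier transform of $u$ in $v$.

**Lemma 9.2.** *We have*
$$
\int_{\mathbf Q}\int_{\Lambda\le|y|\le2\Lambda}\big|\langle y/|y|,\nabla_q\hat u\rangle\big|^2\le K^C\Lambda^{1-c}.
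$$

**Proof.** Lemma 9.1(c) covers the layer of width $C\epsilon$. For a larger dyadic $s$, let $\phi$ be a cutoff at scale $s$, equal to one near the points at distance between $s$ and $2s$ from $\partial\mathbf Q$. There $u=k_\epsilon*(\phi f_1)$.

Put $F=k_{s/10}*f_1$. The contribution of $F$ is at most $Cs^{-2}\mathcal O(Cs)$. The part of $\phi(f_1-F)$ with $|\langle\xi,y\rangle|\le K^{11}|y|/s$ contributes at most $K^Cs^{-2}\mathcal O(Cs)$. Lemma 8.5 bounds both.

At the remaining frequencies $\phi F$ is negligible, and $k_\epsilon$ suppresses $|\xi|\ge K/\epsilon$. By Main Lemma 8.1, each dyadic range $|\langle\xi,y\rangle|\sim R|y|$ contributes at most $R^2\cdot K^C\Lambda^{1-c}R^{-2}$. There are $O(\log^2\Lambda)$ pairs $(s,R)$. ∎

**Proof of Proposition 6.6.** Let $\chi$ be smooth and nonincreasing, equal to one on $[0,1]$ and to zero beyond $2$. Put
$$
Y(y)=b(y)\,y,\qquad b(y)=(1+|y|^2)^{-1/2}\chi(|y|/\Lambda).
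$$
Then $|Y|\le1$, and the symmetric matrix $\nabla Y$ satisfies
$$
\nabla Y\ge(1+|y|^2)^{-3/2}\chi\cdot I-\frac C\Lambda\,1_{\{\Lambda\le|y|\le2\Lambda\}}\frac{y\otimes y}{|y|^2}. \tag{9.3}
$$

The Fourier transform turns $X$ into $i\nabla_y\cdot\nabla_q$. Integrate by parts once in $y$ and twice in $q$. This gives
$$
\iint\langle\nabla Y\,\nabla_q\hat u,\overline{\nabla_q\hat u}\rangle
-\operatorname{Re}\int_{\partial\mathbf Q}\!\int b\sum_e\partial_e\hat u\;\overline{\Omega_e\hat u}
=-2\operatorname{Re}\iint(\nabla_y\cdot\nabla_q\hat u)\,\langle Y,\overline{\nabla_q\hat u}\rangle. \tag{9.4}
$$
Here $e$ runs over an orthonormal frame of principal directions of the face, $n$ is its normal, and $\Omega_e=y_n\partial_{y_e}-y_e\partial_{y_n}$.

Outside the corner region the boundary term is nonnegative. Indeed, $\partial_en=k_ee$ with $k_e\ge0$, because the scatterers are convex. Differentiating $\hat u(q,y)=\hat u(q,h_ay)$ along the face shows that the part of $\partial_e\hat u$ which is odd under $h_a$ equals $-k_e\Omega_e\hat u$. Since $\Omega_e\hat u$ is odd, the boundary term is $\iint b\sum_ek_e|\Omega_e\hat u|^2$.

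In the corner region we use $\|b\,\Omega_e\hat u\|\le C\|vu\|\le C$. By Lemma 9.1(b), the boundary term there is $O(\epsilon^c)$. By Lemma 9.1, the right side of (9.4) is at most
$$
C\epsilon^c+C\Lambda\epsilon^{1/2}(K^C\Lambda)^{1/2}.
$$
By Lemma 9.2, the negative term of (9.3) contributes at most $K^C\Lambda^{-c}$. With $\iota$ small, we conclude that
$$
\int_{\mathbf Q}\int_{|y|\le\Lambda}(1+|y|^2)^{-3/2}|\nabla_q\hat u|^2\le C\Lambda^{-c}. \tag{9.5}
$$

Let $u'$ be the part of $u$ with $|y|\le\Lambda^{c'}$, where $c'$ is small. Let $F(v)$ be its mean over $\mathbf Q$. By Lemma 7.2, $\|f-u'\|\le C\Lambda^{-c}$. The domain $\mathbf Q$ is connected and Lipschitz. So (9.5), Poincaré's inequality, the trace theorem and Lemma 9.1(a) give
$$
\|f-F\|\le C\Lambda^{-c},\qquad\int_{\partial C_a\cap\mathbf Q}\|F-F\circ h_a\|^2\le C\Lambda^{-c}. \tag{9.6}
$$

The pairs whose face has positive area form a connected graph. Otherwise $1_{\mathbf Q}$ would be invariant under translating one group of balls against the rest, which is absurd.

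Fix such a pair $a$. A sufficiently long even product of reflections with normals in $L_a$ is an analytic map onto $SO(L_a)$. So it is a submersion almost everywhere. Hence the product of reflections at independent random points of the face has a density bounded below on an open subset of $SO(L_a)$.

The function $Q\mapsto\|F-F\circ Q\|$ is subadditive on the orthogonal group. By (9.6) it is $O(\Lambda^{-c})$ near the identity of $SO(L_a)$, and therefore on all of $SO(L_a)$. By Baire's theorem, every element of the compact group in (F3) is a product of boundedly many such rotations. Averaging over that group shows that $F$ is within $C\Lambda^{-c}$ of a function of $|v|$.

Thus $g$ is within $C\Lambda^{-c}=C\delta^c$ of a constant. ∎

**Proof of the theorem.** Let $\varphi$ be as in Proposition 6.4, with mean zero. The function $g_{t_1}$ is $C/\lambda$-Lipschitz, and its mean is $O(\lambda)$. Propositions 6.4 and 6.6 give $\|PU^T\varphi\|\le CT^{-c}$. Since $\|\psi-P\psi\|\le C\lambda^{\beta/2}\|\psi\|_{C^\beta}$, we obtain
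$$
|\langle U^T\varphi,\psi\rangle|\le CT^{-c\beta}\|\psi\|_{C^\beta}.
$$

Now let $\varphi$ have mean zero and $\|\varphi\|_{C^\beta}\le1$. Cut it off near the boundary, mollify at scale $\rho$, and correct the mean with a fixed bump function. The result has $C^2$ norm $O(\rho^{-2})$ and differs from $\varphi$ by $O(\rho^{\beta/2})$ in $L^2$. Taking for $\rho$ a small negative power of $T$ proves the theorem, with the names of $\varphi$ and $\psi$ interchanged. ∎

**Concluding remark.** The exponent $\alpha$ is small, depends on the system, and has not been computed. The theorem therefore gives neither integrable correlations nor an estimate uniform in $N$.

For $2rN<1$ the balls can travel in disjoint parallel slabs. A set of measure at least $ct^{-(N-1)}$ then has no collision up to time $t$, which suggests that the true decay is itself a power law. The sharp exponent remains open.
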